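\documentclass{amsart}
\usepackage{amsfonts, amssymb, amsmath, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Heat-flow and gaussian maximisers]{Heat-flow monotonicity and gaussian maximisers for Strichartz norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q41, 42B10, 35K05}
\keywords{Heat-flow, Strichartz estimates, sharp constants, entropy}

\begin{abstract}
We determine all Strichartz norms of the free Schr\"odinger equation which are nondecreasing under quadratic heat-flow: there are only three nontrivial ones. We prove that gaussians are nevertheless the only maximisers for a whole interval of exponents in every dimension, and that they give the asymptotically sharp constant in the classical $L^{2+4/d}_{s,x}$ estimate as $d\to\infty$.
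\end{abstract}

\maketitle

\section{Introduction}

We normalise the Fourier transform on $\R^d$ by
\[
\widehat f(\xi)=(2\pi)^{-d/2}\int_{\R^d}e^{-ix\cdot\xi}f(x)\,dx,
\]
and write $e^{is\Delta}$ and $e^{t\Delta}$ for the operators with multipliers $e^{-is|\xi|^2}$ and $e^{-t|\xi|^2}$. A triple $(d,p,q)$ is called admissible if
\[
p,q\geq2,\qquad (d,p,q)\neq(2,2,\infty),\qquad \frac2p+\frac dq=\frac d2 .
\]
For such triples the Strichartz estimate
\begin{equation}\label{e:Str}
S(f)=S_{p,q}(f):=\|e^{is\Delta}f\|_{L^p_sL^q_x(\R\times\R^d)}\leq C_{p,q}\|f\|_2
\end{equation}
holds (see \cite{KT}), and $C_{p,q}$ will denote the least constant. Strichartz's original exponent is $p=q=q_*:=2+4/d$. On the set of isotropic gaussians
\[
\G=\{ce^{-a|x|^2+b\cdot x}: c\in\C\setminus\{0\},\ \re a>0,\ b\in\C^d\}
\]
the ratio $S(f)/\|f\|_2$ takes a single value $\Gamma_{p,q}$, and for $2<q<\infty$
\[
\Gamma_{p,q}^p=\tfrac12(2/q)^{2/(q-2)} .
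\]

It is known that $C_{p,q}=\Gamma_{p,q}$ for the triples
\begin{equation}\label{e:three}
(1,6,6),\qquad(1,8,4),\qquad(2,4,4);
\end{equation}
see Ozawa and Tsutsumi \cite{OT}, Foschi \cite{Foschi}, Hundertmark and Zharnitsky \cite{HZ} and Carneiro \cite{Ca}. Bennett, Bez, Carbery and Hundertmark \cite{BBCH} proved more: in these three cases
\[
Q_{p,q}(t):=S\big((e^{t\Delta}|f|^2)^{1/2}\big)
\]
is nondecreasing in $t>0$. They raised the question of other exponents, and of reaching new sharp constants in this way. Our first theorem gives the exact range of their result. We omit $q=2$, for which $Q_{p,q}$ is constant.

\begin{theorem}\label{t:flow}
Let $(d,p,q)$ be admissible with $q>2$. The following are equivalent.
\begin{enumerate}
\item[(i)] $Q_{p,q}$ is nondecreasing for every $f\in L^2(\R^d)$.
\item[(ii)] $S(f_1)\leq S(f_2)$ whenever $f_1,f_2\in L^2(\R^d)$ and $0\leq f_1\leq f_2$.
\item[(iii)] $(d,p,q)$ is one of the triples \eqref{e:three}.
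\end{enumerate}
\end{theorem}

For the Hausdorff--Young inequality, the analogous monotonicity was shown to fail at exponents other than even integers by Bennett, Bez and Carbery \cite{BBC}. Here it fails also for all remaining even $q$, and at the endpoints.

The sharp inequality itself may survive the failure of monotonicity. That gaussians are maximisers was conjectured in \cite{HZ} for $p=q$, and by Gon\c{c}alves \cite{Go} in general. Maximisers exist away from the endpoints, by work of Shao \cite{Shao}. Gon\c{c}alves and Negro \cite{GN} proved that gaussians are \emph{local} maximisers when $p=q$. Recently Gon\c{c}alves, Negro and Oliveira e Silva \cite{GNO} extended this to $2<q<\rho_d$ for $d\leq5$, with explicit thresholds $\rho_d$, and to all admissible $q>2$ for $d\geq6$. They also disproved the general conjecture for $d\leq4$ and $q>\rho_d$. To our knowledge $C_{p,q}$ has not been determined for any $q>2$ outside \eqref{e:three}. We determine it for an interval of exponents in each dimension.

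\begin{theorem}\label{t:sharp}
For every $d\geq1$ there exist $q_d>2$ and $c_d>0$ such that, if $(d,p,q)$ is admissible, $2<q\leq q_d$ and $\|f\|_2=1$, then
\[
\|e^{is\Delta}f\|_{L^p_sL^q_x}^p\leq\tfrac12(2/q)^{2/(q-2)}\big(1-c_d\dist_{L^2}(f,\G)^2\big).
\]
In particular $C_{p,q}=\Gamma_{p,q}$, and the maximisers are exactly the elements of $\G$.
\end{theorem}

Behind this lies a sharp inequality which appears in the limit $q\to2$. For $\|f\|_2=1$ and all $d$,
\begin{equation}\label{e:log}
\int_\R\exp\Big(\frac2d\int_{\R^d}|e^{is\Delta}f|^2\log|e^{is\Delta}f|^2\,dx\Big)\,ds\leq\frac1{2e},
\end{equation}
with equality if and only if $f\in\G$. We deduce it from the entropic uncertainty principle and the Blaschke--Santal\'o inequality in the plane.

We do not prove the conjecture of \cite{HZ}, that $C_{q_*,q_*}=\Gamma_{q_*,q_*}$ for $d\geq3$. We do prove it asymptotically: Theorem \ref{t:large} shows that, uniformly for $2<q\leq q_*$,
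\[
(C_{p,q}/\Gamma_{p,q})^p=1+O\big((d^{-1}\log d)^{2/3}\big).
\]

Theorems \ref{t:flow} and \ref{t:sharp} are proved in Sections 2 and 3 respectively. Section 4 treats large dimensions.

\section{Proof of Theorem \ref{t:flow}}

The implication (iii)$\Rightarrow$(i) is \cite[Theorem 1.1]{BBCH}. The implication (i)$\Rightarrow$(ii) rests on the observation that the flow converts rapid oscillation into additional mass. We then test (ii) on sums of widely separated waves.

\begin{lemma}\label{l:order}
Statement \emph{(i)} implies statement \emph{(ii)}.
\end{lemma}

\begin{proof}
The norm $S$ is continuous on $L^2$, and hence weakly lower semicontinuous. For $F\geq0$ we have $(e^{t\Delta}F^2)^{1/2}\to F$ in $L^2$ as $t\to0$, because $\|a^{1/2}-b^{1/2}\|_2^2\leq\|a-b\|_1$. So (i) gives
\[
S(F)\leq S\big((e^{t\Delta}F^2)^{1/2}\big)\qquad(t>0).
\]

By continuity we may assume that $cf_2\leq f_1\leq f_2$ for some $c\in(0,1)$. Put $\vartheta=f_1^2/f_2^2$ where $f_2>0$, and $\vartheta=1$ elsewhere. Let $E_n$ be the set of $x$ for which the fractional part of $nx_1$ is less than $\vartheta(x)$. Then $\one_{E_n}\to\vartheta$ weak-$*$ in $L^\infty$. This is clear for simple $\vartheta$, and follows in general by uniform approximation from above and below.

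Thus $F_n:=\vartheta^{-1}\one_{E_n}f_1$ tends weakly to $f_1$ in $L^2$. On the other hand $F_n^2=\vartheta^{-1}\one_{E_n}f_2^2\leq c^{-2}f_2^2$, so $e^{t\Delta}F_n^2\to e^{t\Delta}f_2^2$ pointwise and, by dominated convergence, in $L^1$. Therefore
\[
S(f_1)\leq\liminf_nS(F_n)\leq\lim_nS\big((e^{t\Delta}F_n^2)^{1/2}\big)=S\big((e^{t\Delta}f_2^2)^{1/2}\big).
\]
Now let $t\to0$.
\end{proof}

\begin{lemma}\label{l:sep}
Let $(\phi_j)_{j\in\mathbb Z}$ be Schwartz functions, absolutely summable in each Schwartz seminorm. As $N\to\infty$, both $S(\sum_j\phi_j(\cdot+Nje_1))$ and $S(\sum_je^{iNjx_1}\phi_j)$ converge to
\[
\Big\|\Big(\sum_j\|e^{is\Delta}\phi_j\|_q^q\Big)^{1/q}\Big\|_{L^p_s},
\]
with a supremum over $j$ if $q=\infty$.
\end{lemma}

\begin{proof}
In modulus, the $j$th wave is the translate of $|e^{is\Delta}\phi_j|$ by $-Nje_1$ in the first case and by $2sNje_1$ in the second. For fixed $s\neq0$ these translates separate, which gives the limit of the $L^q_x$ norm. That norm is dominated by $\sum_j\|e^{is\Delta}\phi_j\|_q\in L^p_s$.
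\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flow}]
Assume (ii). The identity
\[
|e^{is\Delta}f(x)|=|2s|^{-d/2}\big|(e^{-i\Delta/4s}\widehat f\,)(x/2s)\big|
\]
and a change of variables give $S(f)=S(\widehat f)$. Hence
\begin{equation}\label{e:M}
0\leq\widehat{f_1}\leq\widehat{f_2}\quad\Longrightarrow\quad S(f_1)\leq S(f_2).
\end{equation}
We contradict this for each triple outside \eqref{e:three}.

\smallskip
\emph{Case 1: $q$ is finite and not an even integer.} Let $P(z)=\sum a_nz^n$ be a polynomial with $a_n\geq0$, and let $0<t<1$. The function
\[
\psi(\xi)=\sum_{j\in\mathbb Z}t^{|j|}P(e^{-ij})e^{ij\xi}
\]
is the combination, with coefficients $a_n$, of the translates by $n$ of the Poisson kernel. So it is nonnegative and increases with each $a_n$. Fix a nonzero Schwartz function $\phi$ with $\widehat\phi\geq0$, and apply \eqref{e:M} and Lemma \ref{l:sep} to the functions with Fourier transform $\psi(N\xi_1)\widehat\phi(\xi)$. We find that $\sum_jt^{q|j|}|P(e^{-ij})|^q$ is nondecreasing in each $a_n$. Divide by $\sum_jt^{q|j|}$ and let $t\to1$. Since the points $e^{-ij}$ are equidistributed on the circle, $\|P\|_{L^q(\mathbb T)}$ is nondecreasing in each $a_n$.

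This is false, by the classical argument of Hardy--Littlewood and Boas \cite{Boas}. Indeed, let $n=\lceil q/2\rceil+1$. The derivative of $\|1+\tau z+bz^n\|_{L^q(\mathbb T)}^q$ at $b=0$ is $q$ times the coefficient of $z^n$ in $(1+\tau z)^{q/2}(1+\tau\bar z)^{q/2-1}$. This coefficient is $\binom{q/2}{n}\tau^n+O(\tau^{n+2})$, which is negative for small $\tau>0$.

\smallskip
\emph{Case 2: $q=2k$ with $k\geq2$ an integer.} Outside \eqref{e:three} we have $\alpha:=q/p=d(k-1)/2>1$. Choose $\widehat\phi\in C_c^\infty$ positive on the open unit ball and zero elsewhere. Choose a nonzero $\widehat h\in C_c^\infty$ which is nonnegative and supported in $\{\sqrt k<|\xi|<2k-1\}$. Put
\[
G_b(s)=\|e^{is\Delta}(\phi+bh)\|_q^q,\qquad D(s)=\partial_bG_b(s)|_{b=0}.
\]
Expanding the $q$th power gives, for some $c>0$,
\[
D(s)=c\int\cos(s\Lambda)\,\widehat h(\xi_1)\prod_{j=2}^{2k}\widehat\phi(\xi_j),\qquad\Lambda=\sum_{j\leq k}|\xi_j|^2-\sum_{j>k}|\xi_j|^2,
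\]
where the integral is over the subspace $\sum_{j\leq k}\xi_j=\sum_{j>k}\xi_j$. The weight in this integral is not identically zero, since $|\xi_1|<2k-1$. On its support $\Lambda>0$, since $|\xi_1|^2>k$. Being homogeneous, $\Lambda$ has no critical points there. Hence $D(s)=\int\cos(s\lambda)\mu(\lambda)\,d\lambda$ for a nonzero, nonnegative $\mu\in C_c^\infty(0,\infty)$. In particular $D$ is a Schwartz function, and
\begin{equation}\label{e:D}
\int_\R D=0,\qquad\int_\R(1+s^2)^{-\alpha}D(s)\,ds>0,
\end{equation}
the latter because $(1+s^2)^{-\alpha}$ has a positive Fourier transform.

If $\widehat\varphi=e^{-R|\xi|^2}$, then $\|e^{is\Delta}\varphi\|_q^q$ is a positive multiple of $(1+s^2/R^2)^{-\alpha}$. Apply \eqref{e:M} and Lemma \ref{l:sep} to modulations of $\phi+bh$ and of positive multiples of two such gaussians. It follows that for all $A,\kappa>0$ and $R\geq1$ the integral
\[
\int_\R(G_b+AW)^{1/\alpha}\,ds,\qquad W(s)=(1+s^2/R^2)^{-\alpha}+\kappa(1+s^2)^{-\alpha},
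\]
is nondecreasing in $b\geq0$. The integrand is convex in $b$, so we may differentiate under the integral sign at $b=0$. This gives
\[
\int_\R(G_0/A+W)^{1/\alpha-1}D\,ds\geq0 .
\]
The new integrand is dominated by $(1+s^2)^{\alpha-1}|D|$. Letting $A\to\infty$ and then $R\to\infty$, we obtain
\[
\int_\R\big(1+\kappa(1+s^2)^{-\alpha}\big)^{1/\alpha-1}D(s)\,ds\geq0 .
\]
Since $1/\alpha-1<0$, this contradicts \eqref{e:D} for small $\kappa$.

\smallskip
\emph{Case 3: $(d,p,q)=(1,4,\infty)$.} Let $U_1,U_2,V$ be the solutions whose data have Fourier transforms $e^{-\xi^2}$, $2^{1/4}e^{-\sqrt3\xi^2}$ and $\widehat h$, where $0\leq\widehat h\in C_c^\infty$. As before,
\[
\int_\R\max\big(\|U_1(s)+bV(s)\|_\infty,\|U_2(s)\|_\infty\big)^4\,ds
\]
is nondecreasing in $b\geq0$, and its integrand is convex in $b$. The function $|U_1(s,\cdot)|$ attains its maximum only at the origin, and
\[
U_1(s,0)=(2+2is)^{-1/2},\qquad\|U_2(s)\|_\infty^4=\frac1{2(3+s^2)} .
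\]
So $U_1$ has the larger norm exactly when $|s|<1$. The right derivative at $b=0$ is therefore
\[
4\int_{-1}^1|U_1|^2\re(\overline{U_1}V)(s,0)\,ds=c\int_\R\widehat h(\xi)\,\omega(\xi^2)\,d\xi,
\]
where $c>0$ and, by an integration by parts,
\[
\omega(\lambda):=\int_{-1}^1\frac{\cos(\lambda s-\frac12\arctan s)}{(1+s^2)^{3/4}}\,ds=\frac{2^{1/4}\sin(\lambda-\pi/8)}{\lambda}+O(\lambda^{-2}).
\]
Taking $\widehat h\neq0$ supported where $\omega(\xi^2)<0$ gives a contradiction.
\end{proof}

Since $f\mapsto(e^{t\Delta}|f|^2)^{1/2}$ is continuous on $L^2$, the data for which monotonicity fails form an open set. So they may be taken smooth and compactly supported.

\section{Proof of Theorem \ref{t:sharp}}

We view the Strichartz norm as an average of exponentiated R\'enyi entropies, and solve the limiting problem for Shannon entropy exactly. We then return to $q>2$ by compactness and a local estimate, following the scheme of Bianchi and Egnell \cite{BE}. The local estimate has to be uniform as $q\to2$.

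As in \cite{GN,GNO}, we first compactify time. Let
\[
\N=\tfrac12(-\Delta+|x|^2-d),\qquad u_\theta=e^{-i\theta\N}f,\qquad g=\pi^{-d/4}e^{-|x|^2/2},
\]
and let $\E$ denote the average over $\theta\in[0,2\pi]$. The operator $\N$ has eigenvalues $0,1,2,\dots$ and ground state $g$. We have $u_{\theta+\pi/2}=\widehat{u_\theta}$ and $u_{\theta+\pi}(x)=u_\theta(-x)$. For $|\theta|<\pi/2$ the lens transform gives
\begin{equation}\label{e:lens}
|u_\theta(x)|=(\cos\theta)^{-d/2}|e^{is\Delta}f(x/\cos\theta)|,\qquad s=\tfrac12\tan\theta .
\end{equation}
For $\sin\theta\neq0$, Mehler's formula states that, with a constant $c_\theta$ of modulus one and $\chi_\theta(x)=e^{i|x|^2\cot\theta/2}$,
\begin{equation}\label{e:Mehler}
e^{-i\theta\N}F(x)=c_\theta|\sin\theta|^{-d/2}\chi_\theta(x)\,\widehat{\chi_\theta F}(x/\sin\theta).
\end{equation}

For $\phi\in L^2\cap L^{q_*}$ with $\|\phi\|_2=1$, and $0<\eps\leq2/d$, set
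\[
R_\eps(\phi)=\Big(\int|\phi|^{2+2\eps}\Big)^{2/(d\eps)},\qquad R_0(\phi)=\exp\Big(\frac2d\int|\phi|^2\log|\phi|^2\Big)\in[0,\infty).
\]
By Jensen's inequality $R_\eps$ is nondecreasing in $\eps$, and $R_\eps\to R_0$ as $\eps\to0$. For $\|f\|_2=1$ let $\Phi_\eps(f)=\E R_\eps(u_\theta)$. By \eqref{e:lens},
\begin{equation}\label{e:Phi}
S_{p,q}(f)^p=\tfrac\pi2\Phi_\eps(f)\qquad\text{when }q=2+2\eps .
\end{equation}
In particular $u_\theta\in L^{q_*}$ for almost every $\theta$, and $\Phi_\eps(f)$ decreases to $\Phi_0(f)$ as $\eps\downarrow0$. The gaussian values are
\[
\gamma_\eps:=\Phi_\eps(g)=\pi^{-1}(1+\eps)^{-1/\eps},\qquad\gamma_0=(\pi e)^{-1}.
\]
By a \emph{symmetry} we mean a composition of phase rotations, translations, modulations, unitary dilations and operators $e^{is\Delta}$. Symmetries preserve each $\Phi_\eps$ and act transitively on the unit vectors of $\G$.

For $0<\beta\leq1/4$ define $r$ by $1/r=1/2+\beta$. Beckner's inequality \cite{Be} states that
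\begin{equation}\label{e:Beckner}
\|\widehat F\|_{r'}\leq B_\beta\|F\|_r,\qquad B_\beta=(2\pi)^{-d\beta}\big(r^{1/r}/r'^{\,1/r'}\big)^{d/2},
\end{equation}
with equality for $F=g$. Taylor's theorem for $-x\log x$ at $x=1/2$ gives
\begin{equation}\label{e:B}
1\leq(\pi e)^{d\beta}B_\beta\leq e^{3d\beta^3}.
\end{equation}
We also use the Bargmann transform
\[
\B f(z)=\pi^{-d/4}\int_{\R^d}e^{-|w|^2/2+\sqrt2\,w\cdot z-z\cdot z/2}f(w)\,dw\qquad(z\in\C^d).
\]
It is injective, $\B f$ is entire, $|\B f(z)|\leq e^{|z|^2/2}\|f\|_2$, and $\B u_\theta(z)=\B f(e^{-i\theta}z)$; see \cite{Fol}.

The inequality in the next lemma is the entropic uncertainty principle of Hirschman, Beckner \cite{Be} and Bia\l ynicki-Birula--Mycielski \cite{BM}. Its cases of equality were studied by \"Ozaydin and Przebinda \cite{OP}. We need them with no decay assumption on $f$, so we include a proof. It adapts Lieb's tensor product argument \cite{Lieb}.

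\begin{lemma}\label{l:HB}
If $\|f\|_2=1$ and $f,\widehat f\in L^{q_*}$, then $R_0(f)R_0(\widehat f)\leq(\pi e)^{-2}$. If equality holds, then $\B f(z)=\exp(z\cdot Zz+b\cdot z+c)$ with $Z$ a real symmetric matrix.
\end{lemma}

\begin{proof}
Let $\rho=|f|^2$ and $\sigma=|\widehat f|^2$. We may assume that $\rho\log\rho$ and $\sigma\log\sigma$ are integrable, since otherwise the product vanishes. The functions $a_\beta=\rho^\beta f$ and $b_\beta=\sigma^\beta\widehat f$ are unit vectors in $L^r$. As $\beta\to0$,
\[
\|a_\beta-f\|_2^2=\int\rho(\rho^\beta-1)^2=o(\beta).
\]
Indeed, $(\rho^\beta-1)^2/\beta$ is at most $(1-\rho^\beta)|\log\rho|$ where $\rho\leq1$, and at most $\beta\rho^{2\beta}\log^2\rho$ elsewhere, so dominated convergence applies. The same holds for $b_\beta-\widehat f$. Consequently
\begin{align*}
\langle\widehat{a_\beta},b_\beta\rangle&=\int\rho^{1+\beta}+\int\sigma^{1+\beta}-1+\langle\widehat{a_\beta}-\widehat f,b_\beta-\widehat f\,\rangle\\
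&=1+\beta\int(\rho\log\rho+\sigma\log\sigma)+o(\beta).
\end{align*}
The left side has modulus at most $\|\widehat{a_\beta}\|_{r'}\leq B_\beta=1-d\beta\log(\pi e)+o(\beta)$. This proves the inequality, and shows that in the case of equality $\|\widehat{a_\beta}\|_{r'}\geq B_\beta-o(\beta)$.

Suppose then that equality holds. On $\R^{2d}$ define
\[
A_\beta(x,y)=\|g\|_r^{-1}\,a_\beta\Big(\frac{x+y}{\sqrt2}\Big)g\Big(\frac{x-y}{\sqrt2}\Big),\qquad K_\beta(\xi,y)=|\mathcal F_xA_\beta(\xi,y)|^r,
\]
where $\mathcal F_x$ is the Fourier transform in $x$. Then $\|A_\beta\|_r=1$ and $\|\widehat{A_\beta}\|_{r'}\geq B_\beta^2-o(\beta)$. Let $\kappa=r'/r$, so that $1+4\beta\leq\kappa\leq2$ for small $\beta$. Apply in turn \eqref{e:Beckner} in $y$, Minkowski's inequality, and \eqref{e:Beckner} in $x$. This yields
\begin{equation}\label{e:Mink}
B_\beta^r-o(\beta)\leq\Big\|\int K_\beta(\cdot,y)\,dy\Big\|_\kappa\leq\int\|K_\beta(\cdot,y)\|_\kappa\,dy\leq B_\beta^r .
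\end{equation}

For unit vectors $k,n\in L^\kappa$, the uniform convexity inequality of \cite{BCL} gives $\|k+n\|_\kappa\leq2-\frac{\kappa-1}4\|k-n\|_\kappa^2$. For $k,n\geq0$ it follows that
\[
\tfrac{\kappa-1}4\|k-n\|_\kappa^2\leq1-\int kn^{\kappa-1}.
\]
Put $m_\beta(y)=\|K_\beta(\cdot,y)\|_\kappa$. Take $k=K_\beta(\cdot,y)/m_\beta(y)$, and take for $n=n_\beta$ the normalisation of $\int K_\beta\,dy$ in $L^\kappa$. Multiply by $m_\beta(y)$ and integrate in $y$. The right side becomes the difference between the middle terms of \eqref{e:Mink}, which is $o(\beta)$. Since $\kappa-1\geq4\beta$, the Cauchy--Schwarz inequality gives
\[
\int\|K_\beta(\cdot,y)-m_\beta(y)n_\beta\|_\kappa\,dy\to0 .
\]
Thus $K_\beta(\xi,y)-n_\beta(\xi)m_\beta(y)\to0$ in $L^1_{\rm loc}$. Also $A_\beta\to A_0$ in $L^2$. Along a subsequence, therefore, the products $n_\beta(\xi)m_\beta(y)$ converge almost everywhere to
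\[
K_0(\xi,y)=|\mathcal F_xA_0(\xi,y)|^2=\pi^{-d}e^{-|y|^2-|\xi|^2}|\B f(y-i\xi)|^2 .
\]
By continuity,
\begin{equation}\label{e:prod}
K_0(\xi,y)K_0(\xi',y')=K_0(\xi,y')K_0(\xi',y)\qquad\text{for all }\xi,\xi',y,y'.
\end{equation}
If $\B f$ had a zero, then by \eqref{e:prod} it would vanish on a translate of $\R^d$ or of $i\R^d$, and hence identically. So $\B f=e^P$ with $P$ entire. Since $\re P\leq|z|^2/2$, $P$ is a polynomial of degree at most two. Finally \eqref{e:prod} excludes terms $y_j\xi_l$ from $\re P(y-i\xi)$, so the quadratic part of $P$ has real coefficients.
\end{proof}

By \eqref{e:lens}, the next statement is equivalent to \eqref{e:log}. Related entropic inequalities for finitely many values of $\theta$ were conjectured by Kechrimparis and Weigert \cite{KW}; see also \cite{four}. We write $v\wedge w=v_1w_2-v_2w_1$ for $v,w\in\R^2\cong\C$.

\begin{proposition}\label{p:log}
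If $\|f\|_2=1$ then $\Phi_0(f)\leq\gamma_0$, with equality if and only if $f\in\G$.
\end{proposition}

\begin{proof}
Define $\varrho(\theta)=(\pi eR_0(u_\theta))^{1/2}$ if $u_\theta\in L^{q_*}$, and $\varrho(\theta)=0$ on the remaining null set. The unitary dilation $\phi\mapsto\lambda^{-d/2}\phi(\cdot/\lambda)$ multiplies $R_0$ by $\lambda^{-2}$. So \eqref{e:Mehler} and Lemma \ref{l:HB} give
\[
\varrho(\theta)\varrho(\theta')|\sin(\theta-\theta')|\leq1\qquad\text{for all }\theta,\theta'.
\]
The set $K=\{\lambda e^{i\theta}:0\leq\lambda\leq\varrho(\theta)\}$ is symmetric about the origin and has area $\pi\Phi_0(f)/\gamma_0$, which we may assume to be positive. Its closed convex hull $L$ satisfies $|v\wedge w|\leq1$ for all $v,w\in L$. Hence $L$ is a symmetric convex body, and its rotation by a right angle lies in the polar body $L^\circ$. The Blaschke--Santal\'o inequality states that $|L||L^\circ|\leq\pi^2$, with equality only for ellipses; see \cite[Chapter 10]{Sch}. Therefore $|K|\leq|L|\leq\pi$, as required.

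If equality holds, then $\varrho$ agrees almost everywhere with the radial function of a centred ellipse of area $\pi$. By \eqref{e:lens} this means that, for some $\lambda>0$ and $s_0\in\R$,
\[
\pi eR_0(e^{is\Delta}f)=\big(\lambda^2+4\lambda^{-2}(s-s_0)^2\big)^{-1}\qquad\text{for almost every }s .
\]
After applying a symmetry we may take $\lambda=1$ and $s_0=0$, so that $\varrho=1$ almost everywhere. Then almost every $u_\theta$ gives equality in Lemma \ref{l:HB}. Hence $\B f(z)=\exp(z\cdot Zz+b\cdot z+c)$, where $e^{-2i\theta}Z$ is real for almost every $\theta$. Thus $Z=0$, and $f$ is a multiple of $e^{-|x|^2/2+\sqrt2\,b\cdot x}$. The converse is clear.
\end{proof}

\begin{lemma}\label{l:compact}
Suppose that $\eps_n\downarrow0$, $\|f_n\|_2=1$ and $\liminf\Phi_{\eps_n}(f_n)\geq\gamma_0$. Then $\dist(f_n,\G)\to0$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. We use the linear profile decomposition \cite{BV}, in the form given in \cite[Theorem 1.4 and Lemma 1.7]{Shao}. After passing to a subsequence there are $\phi_j\in L^2$ and symmetries $\sigma_n^j$ such that the remainders $w_n^J=f_n-\sum_{j\leq J}\sigma_n^j\phi_j$ satisfy
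\[
\lim_n\|w_n^J\|_2^2=1-\sum_{j\leq J}\|\phi_j\|_2^2,\qquad\lim_J\limsup_nS_{q_*,q_*}(w_n^J)=0,
\]
and such that, for each admissible triple with $2<q\leq q_*$,
\[
\limsup_nS\Big(\sum_{j\leq J}\sigma_n^j\phi_j\Big)^q\leq\sum_{j\leq J}S(\phi_j)^q .
\]
By interpolation with $L^\infty_sL^2_x$, the remainders are also negligible for these triples. Hence $\limsup_nS(f_n)^q\leq\sum_jS(\phi_j)^q$.

Discard any zero profiles, and write $\phi_j=m_j^{1/2}\psi_j$ with $\|\psi_j\|_2=1$, so that $\sum m_j\leq1$. Fix $\eps\in(0,2/d]$, and put $q=2+2\eps$ and $\alpha=q/p=d\eps/2\leq1$. For large $n$ we have $\Phi_\eps(f_n)\geq\Phi_{\eps_n}(f_n)$. So \eqref{e:Phi} and H\"older's inequality give
\[
\gamma_0^\alpha\leq\sum_jm_j\big(m_j^{2/d}\Phi_\eps(\psi_j)\big)^\alpha\leq\Big(\sum_jm_j^{1+2/d}\Phi_\eps(\psi_j)\Big)^\alpha .
\]
The numbers $\Phi_\eps(\psi_j)\leq\Phi_{2/d}(\psi_j)$ are uniformly bounded. Taking $\alpha$th roots and letting $\eps\to0$, we get $\gamma_0\leq\sum_jm_j^{1+2/d}\Phi_0(\psi_j)$. By Proposition \ref{p:log} there is exactly one profile, it has mass one, and it belongs to $\G$. The remainder then tends to zero in $L^2$.
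\end{proof}

Let $T$ be the complex span of $g,x_1g,\dots,x_dg$ and $|x|^2g$. This is the tangent space to $\G$ at $g$, and it is invariant under $e^{-i\theta\N}$. For each fixed $q$, an estimate of the following kind is contained in \cite{GNO}. What we need is that $\delta_0$ does not depend on $\eps$.

\begin{lemma}\label{l:local}
There exist $\eps_0,\delta_0>0$, depending only on $d$, such that if $0<\eps\leq\eps_0$, $h\perp T$ and $\delta:=\|h\|_2\leq\delta_0$, then
\[
\Phi_\eps\Big(\frac{g+h}{\|g+h\|_2}\Big)\leq\gamma_\eps\Big(1-\frac{\delta^2}d\Big).
\]
\end{lemma}

\begin{proof}
Write $v_\theta=e^{-i\theta\N}h$. Constants $C$ depend only on $d$.

\smallskip
\emph{Step 1.} There exists $M=M(d)$ such that
\begin{equation}\label{e:gap}
\E\int\min(|x|^2,M)|v_\theta|^2\geq\big(\tfrac d2+2-\tfrac18\big)\delta^2 .
\end{equation}
Let $\Pi_n=\E\,e^{in\theta}e^{-i\theta\N}$ be the $n$th spectral projection of $\N$. Since $\Pi_0h=\Pi_1h=0$, the left side of \eqref{e:gap} equals $\sum_{n\geq2}\int\min(|x|^2,M)|\Pi_nh|^2$.

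Let $B=\{|x|^2\leq d/2+3\}$. By \eqref{e:Mehler}, the bounded family $\one_Be^{-i\theta\N}\one_B$ is norm continuous for $\theta\notin\pi\mathbb Z$. The Riemann--Lebesgue lemma therefore gives $\|\one_B\Pi_n\|^2=\|\one_B\Pi_n\one_B\|\to0$. This yields the required bound for all terms with $n\geq n_0(d)$, whenever $M\geq d/2+3$. The remaining eigenspaces are finite in number and in dimension, and $\int|x|^2|\Pi_nh|^2=(d/2+n)\|\Pi_nh\|_2^2$. So they too satisfy the bound once $M$ is large.

\smallskip
\emph{Step 2.} Let $I=\int g^{2+2\eps}=\pi^{-d\eps/2}(1+\eps)^{-d/2}$. For $\zeta\in\C$ and $t\geq0$ put
\[
\Psi(\zeta)=\frac{I^{-1}|\zeta|^{2+2\eps}-|\zeta|^2}\eps,\qquad\ell_\eps(t)=\frac{(1+\eps)I^{-1}t^{2\eps}-1}\eps .
\]
We claim that for all small $\eps$, all $x\in\R^d$ and all $z\in\C$, with $g=g(x)$,
\begin{equation}\label{e:point}
\Psi(g+z)\leq\Psi(g)+2\ell_\eps(g)g\re z+Y_x(z)+C|z|^{q_*},
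\end{equation}
where
\[
Y_x(z)=\big(1+\tfrac d2+\tfrac18-\min(|x|^2,M)\big)|z|^2+2(\re z)^2 .
\]
The function $\Psi$ is $C^2$, with $D\Psi(\zeta)[z]=2\ell_\eps(|\zeta|)\re(\bar\zeta z)$ and
\begin{equation}\label{e:Hess}
\tfrac12D^2\Psi(\zeta)[z,z]=\ell_\eps(|\zeta|)|z|^2+2(1+\eps)I^{-1}|\zeta|^{2\eps}\big(\re(\bar\zeta z)/|\zeta|\big)^2 .
\end{equation}
By Taylor's theorem it suffices to bound \eqref{e:Hess} by $Y_x(z)+C|z|^{q_*}$ whenever $|\zeta-g(x)|\leq|z|$.

The function $\ell_\eps$ is increasing. As $\eps\to0$ it converges locally uniformly on $(0,\infty)$ to $\ell_0(t)=1+\frac d2\log(\pi e)+\log t^2$, and $\ell_0(g(x))=1+\frac d2-|x|^2$. Choose $\tau>0$ small in terms of $M$ and $d$, and consider three cases.

If $|z|\leq\tau$ and $|x|^2\leq M+3$, then $\zeta$ is close to $g(x)$, which is bounded below. So \eqref{e:Hess} is at most $Y_x(z)$ for small $\eps$.

If $|z|\leq\tau$ and $|x|^2>M+3$, then monotonicity gives $\ell_\eps(|\zeta|)\leq1+\frac d2+\frac18-M-3$ for small $\eps$. The last term in \eqref{e:Hess} is at most $3|z|^2$, so the same bound holds.

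If $|z|>\tau$, we use that $(t^{2\eps}-1)/\eps$ increases with $\eps$, whence $\ell_\eps(t)\leq C(1+t)^{4/d}$. Both \eqref{e:Hess} and $|Y_x(z)|$ are then at most $C|z|^{q_*}$. This proves \eqref{e:point}.

\smallskip
\emph{Step 3.} Since $\int\Psi(g)=0$, integrating \eqref{e:point} gives
\[
J(\theta):=\int\Psi(g+v_\theta)\leq L(\theta)+Y(\theta)+CE(\theta),
\]
where
\[
L=2\re\int\ell_\eps(g)g\,v_\theta,\qquad Y=\int Y_x(v_\theta(x))\,dx,\qquad E=\|v_\theta\|_{q_*}^{q_*}.
\]
As $\eps\to0$, $\ell_\eps(g)g$ converges in $L^2$ to $(1+\frac d2-|x|^2)g\in T$. Since $v_\theta\perp T$, we have $|L|\leq\omega(\eps)\delta$ with $\omega(\eps)\to0$. Since $v_\theta$ involves only the frequencies $e^{-in\theta}$ with $n\geq2$, we have $\E L=0$ and $\E\int2(\re v_\theta)^2=\delta^2$. Hence \eqref{e:gap} gives $\E Y\leq\delta^2/4$. Moreover $|Y|\leq C\delta^2$, and $\E E\leq C\delta^{q_*}$ by \eqref{e:Str}.

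Put $\mu=\|g+h\|_2^2=1+\delta^2$ and $X(\theta)=\mu^{2/d}\gamma_\eps^{-1}R_\eps(\mu^{-1/2}(g+v_\theta))$. Since $\gamma_\eps=I^{2/(d\eps)}$,
\[
X=\Big(1+\frac{\eps J}\mu\Big)^{2/(d\eps)}\leq\exp\Big(\frac{2J}{d\mu}\Big).
\]
Where $E\leq1$, we insert the bound for $J$ and expand the exponential to obtain
\[
X\leq1+\frac2{d\mu}(L+Y)+C(L^2+\delta^4+E).
\]
Where $E>1$ the same inequality holds with a larger $C$, because $R_\eps\leq R_{2/d}$ gives $X\leq CE$ there. Averaging in $\theta$, we find that
\[
\gamma_\eps^{-1}\Phi_\eps\big(\mu^{-1/2}(g+h)\big)\leq(1+\delta^2)^{-2/d}\Big(1+\frac{\delta^2}{2d}+C\big(\omega(\eps)^2\delta^2+\delta^4+\delta^{q_*}\big)\Big).
\]
This is at most $1-\delta^2/d$ when $\eps$ and $\delta$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
If the theorem fails, then by \eqref{e:Phi} there are $\eps_n\downarrow0$ and unit vectors $f_n$ with
\begin{equation}\label{e:contra}
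\Phi_{\eps_n}(f_n)>\gamma_{\eps_n}\big(1-n^{-1}\dist(f_n,\G)^2\big).
\end{equation}
By Lemma \ref{l:compact}, $\dist(f_n,\G)\to0$. A bounded sequence in $\G$ has a subsequence which either converges in $\G$ or tends weakly to zero. So the distance is attained once it is less than one. After a symmetry, the nearest point is a positive multiple of $g$, and $f_n=(g+h_n)/\|g+h_n\|_2$ with $h_n\perp T$. Here $\dist(f_n,\G)=\|h_n\|_2/\|g+h_n\|_2$, so $\|h_n\|_2\to0$. For large $n$, Lemma \ref{l:local} contradicts \eqref{e:contra}.
\end{proof}

\section{Further results}

\subsection{Higher dimensions}
The geometry behind Proposition \ref{p:log} also controls the classical Strichartz norm when $d$ is large. In this section $A$ denotes an absolute constant, which may change from line to line.

\begin{theorem}\label{t:large}
If $d\geq2$ and $(d,p,q)$ is admissible with $2<q\leq2+4/d$, then
\[
\Gamma_{p,q}^p\leq C_{p,q}^p\leq\Big(1+A\Big(\frac{\log d}d\Big)^{2/3}\Big)\Gamma_{p,q}^p .
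\]
In particular, the sharp constant in the $L^{2+4/d}_{s,x}$ estimate tends to $(2e)^{-1/2}$ as $d\to\infty$.
\end{theorem}

We shall replace the set $K$ by a family of vectors $f_v\in L^2(\R^d)$, indexed by $v\in\R^2$, such that $f_v$ and $f_w$ are almost orthogonal when $|v\wedge w|>1$. This calls for a Hilbert space version of the bound $|K|\leq\pi$. We obtain one in the manner of Lov\'asz's spectral bound for independent sets \cite{Lov}.

\begin{lemma}\label{l:kernel}
For $0<\delta\leq1$ there is a continuous function $k:\R\to\R$, with $k=1$ on $[-1-\delta,1+\delta]$ and $|k|\leq A\delta^{-2}$, such that
\[
\Big|\iint k(v\wedge w)\langle a(v),a(w)\rangle\,dv\,dw\Big|\leq\pi(1+2\delta)\int\|a(v)\|^2\,dv
\]
for every bounded, measurable, compactly supported function $a$ from $\R^2$ to a separable Hilbert space.
\end{lemma}

\begin{proof}
We use two classical Bessel integrals \cite[\S13.42, \S13.24]{Wat}:
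\[
\int_0^\infty J_2(\tau)\sin(s\tau)\,d\tau=2s\quad(|s|<1),\qquad\int_0^\infty J_2(\tau)\tau^{it}\,d\tau=2^{it}\frac{\Gamma(\frac{3+it}2)}{\Gamma(\frac{3-it}2)}\quad(t\in\R).
\]
Both converge locally uniformly, and the second has modulus one. Choose a nonnegative $\chi\in C_c^\infty(1+\delta,1+2\delta)$ with $\int\chi=1$ and $\|\chi^{(l)}\|_1\leq A\delta^{-l}$ for $l\leq3$. Define
\[
j(\tau)=\int\chi(\lambda)\lambda^2J_2(\lambda\tau)\,d\lambda,\qquad k(s)=\frac12\int_0^\infty\tau j(\tau)\cos(s\tau)\,d\tau .
\]
Integrating by parts three times, using $(z^{\nu+1}J_{\nu+1})'=z^{\nu+1}J_\nu$ and $|J_\nu|\leq1$, gives $|j(\tau)|\leq A\min(1,(\delta\tau)^{-3})$. So $k$ is continuous and $|k|\leq A\delta^{-2}$. For $|s|\leq1+\delta$ the first Bessel integral gives
\[
\int_0^sk=\frac12\int_0^\infty j(\tau)\sin(s\tau)\,d\tau=s,
\]
so $k=1$ on this interval.

By expanding in an orthonormal basis, we may assume that $a$ is scalar. Put $b(v)=\frac12(\widehat a(iv)+\widehat a(-iv))$, where $iv$ is the rotation of $v$ by a right angle. Then $\|b\|_2\leq\|a\|_2$, and
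\[
\int k(v\wedge w)a(w)\,dw=\pi\int_0^\infty j(\tau)\,\tau b(\tau v)\,d\tau .
\]
The maps $b\mapsto\tau b(\tau\,\cdot)$ form a unitary group on $L^2(\R^2)$. By the spectral theorem and the second Bessel integral, the right side has $L^2$ norm at most
\[
\pi\|b\|_2\sup_{t\in\R}\Big|\int_0^\infty j(\tau)\tau^{it}\,d\tau\Big|\leq\pi\|b\|_2\int\chi(\lambda)\lambda\,d\lambda\leq\pi(1+2\delta)\|a\|_2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:large}]
Let $\delta=(64d^{-1}\log d)^{2/3}$ and $\beta=\sqrt\delta/4$. We have $\Phi_\eps\leq\Phi_{2/d}$ and $\gamma_\eps\geq\gamma_0$, and any finite set of dimensions can be absorbed into $A$. So it suffices to show that $\Phi_{2/d}(f)\leq(1+6\delta)\gamma_0$ when $d$ is large and $f$ is a Schwartz function with $\|f\|_2=1$. In particular we may assume that $\delta\leq1/2$ and $d\beta\geq1$.

For $v=\lambda e^{i\theta}\neq0$ define
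\[
E_v=\{x:\pi e|u_\theta(x)|^{4/d}>\lambda^2\},\qquad f_v=e^{i\theta\N}(\one_{E_v}u_\theta),\qquad m(v)=\|f_v\|_2^2 .
\]
Since $u_\theta$ is uniformly bounded, $f_v=0$ for large $|v|$. Moreover $\langle f_v,f\rangle=m(v)$, and integration in polar coordinates gives
\[
\mathcal I:=\int_{\R^2}m(v)\,dv=\pi\Phi_{2/d}(f)/\gamma_0 .
\]
By the Cauchy--Schwarz inequality and Lemma \ref{l:kernel},
\begin{equation}\label{e:main}
\mathcal I^2\leq\Big\|\int f_v\,dv\Big\|_2^2\leq\pi(1+2\delta)\mathcal I+A\delta^{-2}\iint_{|v\wedge w|>1+\delta}|\langle f_v,f_w\rangle|\,dv\,dw .
\end{equation}

Chebyshev's inequality gives $|E_v|\leq m(v)(\pi e)^{d/2}\lambda^{-d}$. With $1/r=1/2+\beta$, H\"older's inequality then gives
\[
\|\one_{E_v}u_\theta\|_r\leq m(v)^{1/2+\beta}(\pi e)^{d\beta/2}\lambda^{-d\beta}.
\]
By \eqref{e:Mehler} and \eqref{e:Beckner}, the norm of $e^{-i\theta\N}$ from $L^r$ to $L^{r'}$ is at most $B_\beta|\sin\theta|^{-d\beta}$. Using \eqref{e:B}, we deduce that
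\[
|\langle f_v,f_w\rangle|\leq e^{3d\beta^3}|v\wedge w|^{-d\beta}\big(m(v)m(w)\big)^{1/2+\beta}.
\]
If $|v\wedge w|>1+\delta$, then
\[
e^{3d\beta^3}|v\wedge w|^{-d\beta}\leq e^{3d\beta^3}(1+\delta)^{1-d\beta}|v\wedge w|^{\beta-1}\leq2d^{-5}|v\wedge w|^{\beta-1},
\]
because $3d\beta^3-d\beta\log(1+\delta)\leq-\frac5{64}d\delta^{3/2}=-5\log d$. So the last integral in \eqref{e:main} is at most
\begin{equation}\label{e:err}
2d^{-5}\int_0^{2\pi}\!\!\int_0^{2\pi}\frac{\mu(\theta)\mu(\theta')}{|\sin(\theta-\theta')|^{1-\beta}}\,d\theta\,d\theta',\qquad\mu(\theta):=\int_0^\infty m(\lambda e^{i\theta})^{1/2+\beta}\lambda^\beta\,d\lambda .
\end{equation}

Put $P(\theta)^2=2\int_0^\infty m(\lambda e^{i\theta})\lambda\,d\lambda$, so that $\int_0^{2\pi}P^2=2\mathcal I$. Since $m\leq1$ and $m$ is nonincreasing along rays, $m(\lambda e^{i\theta})\leq\min(1,P(\theta)^2/\lambda^2)$. Hence $\mu\leq2\beta^{-1}P^{1+\beta}$. The Hardy--Littlewood--Sobolev inequality on the line, for the kernel $|\theta|^{\beta-1}$ and two functions in $L^{2/(1+\beta)}$, holds with constant at most $A/\beta$; see \cite[Theorem 4.3]{LL}. Applying it at each zero of the sine, we bound \eqref{e:err} by $Ad^{-5}\beta^{-3}\mathcal I^{1+\beta}$.

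For large $d$ we have $A\delta^{-2}\beta^{-3}d^{-5}\leq\delta$, and so \eqref{e:main} gives
\[
\mathcal I\leq\pi(1+2\delta)+\delta\mathcal I^\beta .
\]
Thus either $\mathcal I\leq1$, or $\mathcal I\leq\pi(1+2\delta)/(1-\delta)\leq\pi(1+6\delta)$. This completes the proof.
\end{proof}

\subsection{The remaining exponents}
We close with the limits of these results.

\begin{rems}
(1) The number $q_d$ in Theorem \ref{t:sharp} comes from the compactness argument in Lemma \ref{l:compact}, and we have no explicit lower bound for $q_d-2$. Some restriction on $q$ is necessary for $d\leq4$, by \cite{GNO}.

(2) Theorems \ref{t:flow} and \ref{t:sharp} together show that, in every dimension, there are exponents for which gaussians are the only maximisers although $Q_{p,q}$ is not always monotone.

(3) Whether $C_{q_*,q_*}=\Gamma_{q_*,q_*}$ for $d\geq3$ remains open. By Theorem \ref{t:large}, a counterexample could exceed the gaussian value only by a factor $1+O((d^{-1}\log d)^{2/3})$. By Theorem \ref{t:flow}, no proof can proceed through the monotonicity of $Q_{q_*,q_*}$ for all data.
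\end{rems}

\end{document}
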